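\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\mb}[1]{{\mathbf #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}

\begin{document}

\title[Current large deviations at phase coexistence]
{Large deviations of the empirical current in a lattice gas with phase coexistence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the large deviation principle for the empirical current and density of the Kawasaki dynamics of the Ising model at low temperature, in the diffusive scaling and in every dimension $d\ge2$. The initial profile is arbitrary and the paths may enter the coexistence region. The rate functional is the one postulated by the macroscopic fluctuation theory. The conductivity is continuous, and it is a positive constant on the coexistence interval, where the diffusion coefficient vanishes. We also derive Ohm's law for the coexisting phases. The main step is a proof of Varadhan's characterization of closed forms for these phases which uses no spectral gap.
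\end{abstract}

\maketitle

\section{Introduction}

At the macroscopic level, a diffusive system with one conservation law is described by its diffusion coefficient $D(\rho)$ and its conductivity $\sigma(\rho)$. The macroscopic fluctuation theory \cite{MFT} postulates that these two functions also govern rare events. In a system of side $N$, the probability of observing a current $j$ and a density $\rho$ such that $\partial_t\rho+\nabla\cdot j=0$ should behave as
\begin{equation}\label{mft}
\exp\Big\{-N^d\int_0^T\!dt\int du\,\frac{|j+D(\rho)\nabla\rho|^2}{4\sigma(\rho)}\Big\}.
\end{equation}
Bertini, De Sole, Gabrielli, Jona-Lasinio and Landim \cite{B5} proved this formula for the symmetric simple exclusion process, extending the result of \cite{KOV} on the density. They then took it as the expected rate functional of a general lattice gas and based on it their analysis of dynamical phase transitions. See \cite{BGL} for further developments.

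A lattice gas with a genuine interaction is in general not of gradient type, and its scaling limits rest on the method of Varadhan \cite{V}. The first large deviation principle for a non gradient system is due to Quastel \cite{Q}; see also \cite{QRV}. For lattice gases reversible with respect to Gibbs measures, Varadhan and Yau \cite{VY} obtained the hydrodynamic limit, and Bertini, Faggionato and Gabrielli \cite{BFG} the large deviations of the density. Both works assume strong mixing uniformly in the chemical potential, which rules out phase transitions. The more recent approaches \cite{BS,FGW} concern product measures. In the presence of phase transitions, Rezakhanlou \cite{R} derived the hydrodynamic limit of a gradient Ginzburg--Landau model, and Spohn and Yau \cite{SY} bounded the conductivity of lattice gases from below. To our knowledge, \eqref{mft} has not been established for any short range lattice gas with coexisting phases.

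In this paper we prove \eqref{mft} for the Kawasaki dynamics of the Ising model at all sufficiently low temperatures. On the coexistence interval $[\rho_-,\rho_+]$ we have $D=0$, while $\sigma$ is a positive constant. A path which stays in this interval thus costs $\iint|j|^2/4\sigma(\rho_-)$, however irregular its density is. The current produced there by a weak field $E$ is $\sigma(\rho_-)E$, whatever the arrangement of the two phases.

A prescribed current may flow through regions where the chemical potential is exactly at its transition value. We therefore need the non gradient method for the two coexisting phases themselves. This method is based on a spectral gap of order $L^{-2}$ in boxes of side $L$, a bound which is known to fail at low temperature \cite{CCM}. In $d=2$ even the non conservative dynamics with plus boundary condition has no uniform gap \cite{BM}. We replace the gap by three arguments.
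\begin{itemize}
\item[(1)] A droplet can be erased one site at a time without ever exceeding its initial energy. This yields a Poincar\'e inequality for spin flips, with random weights of bounded average.
\item[(2)] The sites of a sublattice whose neighbors are empty carry independent Bernoulli variables. Used as a reservoir of particles, they turn exchanges into flips.
\item[(3)] The boundary terms of Varadhan's argument are controlled, without any mixing, by conditioning on a set selected through a random growth process.
\end{itemize}
For the lower bound there is a further difficulty: the rate functional is degenerate, and its paths have discontinuous densities. We regularize a path at the price of changing its total mass, and then restore the initial datum by $L^1$ contraction.

The proof covers the whole high temperature phase as well. It does not cover the critical temperature and an interval below it, and it requires rates which are symmetric between particles and holes.

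\section{Notation and results}

Fix $d\ge2$. Let $\bb T_N^d=(\bb Z/N\bb Z)^d$, let $\bb T^d$ be the unit torus and $\Lambda_L=[-L,L]^d\cap\bb Z^d$. A configuration $\eta$ assigns $\eta_x\in\{0,1\}$ to each site of $\bb T_N^d$ or $\bb Z^d$. We write $\eta^x$ for $\eta$ flipped at $x$, and $\eta^{xy}$ for $\eta$ with the values at $x$ and $y$ exchanged. Set $\nabla_xF(\eta)=F(\eta^x)-F(\eta)$ and $\nabla_{xy}F(\eta)=F(\eta^{xy})-F(\eta)$. For a bond $b=\{x,y\}$ of nearest neighbors we write $\eta^b$ and $\nabla_b$, and we set $b_i=\{0,e_i\}$. Translations are denoted by $\tau_x$, the $\sigma$-algebra of the variables in $S$ by $\mc F_S$, and the average of $\eta$ over $\Lambda_n$ by $\bar\eta_n$. Finally $\chi(\rho)=\rho(1-\rho)$, and $\iint$ is the integral over $[0,T]\times\bb T^d$.

The Hamiltonian and the generator are
$$
H(\eta)=\beta\sum_{b=\{x,y\}}(\eta_x-\eta_y)^2,\qquad L_NF=N^2\sum_bc_b\,\nabla_bF .
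$$
The rates $c_b$ are strictly positive local functions. They are covariant under the symmetries of $\bb Z^d$, invariant under $\eta\mapsto1-\eta$, and satisfy $c_b(\eta)=c_b(\eta^b)e^{-\nabla_bH(\eta)}$. The Metropolis and heat bath rates are examples. The process $\eta(t)$ is reversible for the probability $m_N\propto e^{-H}$ on $\{0,1\}^{\bb T^d_N}$.

Let $\beta_c$ be the critical value of $\beta$. \emph{Throughout the paper $\beta<\beta_c$ or $\beta\ge\beta_0$}, where $\beta_0=\beta_0(d)$ is a large constant. Gibbs measures with chemical potential $\lambda$ are defined by the weight $\exp\{-H+\lambda\sum_x\eta_x\}$. We use the following classical facts.

\smallskip
(E1) The ergodic translation invariant Gibbs measures, called \emph{pure phases}, are indexed by their density: they are the measures $\mu_\rho$, $\rho\in(0,\rho_-]\cup[\rho_+,1)$. Here $\rho_+=1-\rho_-$, with $\rho_-=1/2$ if $\beta<\beta_c$ and $\rho_-<1/2$ if $\beta\ge\beta_0$. The pure phases are mixing and invariant under the lattice symmetries \cite{Bo,FV}. For $\rho_-<\rho<\rho_+$ let $\mu_\rho$ be the mixture of $\mu_{\rho_\pm}$ with density $\rho$, and let $\mu_0,\mu_1$ be Dirac masses. Then $\rho\mapsto\mu_\rho$ is weakly continuous on $[0,1]$. The chemical potential $\lambda(\rho)$ is continuous and vanishes on $[\rho_-,\rho_+]$.

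(E2) On $(0,\rho_-)\cup(\rho_+,1)$ the function $\lambda$ is $C^1$ and $C^{-1}\le\chi\lambda'\le C$. In every pure phase the variance of $\bar\eta_n$ is at most $Cn^{-d}$. This follows from the Lee--Yang theorem, the GHS inequality and the finiteness of the susceptibility of $\mu_{\rho_\pm}$ \cite{ABF,FV}.

(E3) Let $\nu$ be a translation invariant probability such that $\nu[F(\eta^b)e^{-\nabla_bH}]=\nu[F]$ for all bonds $b$ and local functions $F$. Then $\nu$ is a mixture of pure phases and of $\mu_0,\mu_1$ \cite{G}.
\smallskip

The conductivity of a pure phase is given by the variational form of the Green--Kubo formula \cite{Sp},
\begin{equation}\label{gk}
\sigma(\rho)=\frac12\inf_g\sum_{i=1}^d\mu_\rho\Big[c_{b_i}\Big(\delta_{i1}(\eta_0-\eta_{e_i})+\sum_x\nabla_{b_i}\tau_xg\Big)^2\Big],
\end{equation}
where $g$ runs over the local functions. By symmetry $\sigma(\rho_-)=\sigma(\rho_+)$. We give $\sigma$ this value on $[\rho_-,\rho_+]$ and set $\sigma(0)=\sigma(1)=0$.

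\begin{proposition}\label{p:sigma}
The function $\sigma$ is continuous on $[0,1]$, and $C^{-1}\chi\le\sigma\le C\chi$.
\end{proposition}

Let $\varphi(\rho)=\int_{1/2}^\rho\sigma\,d\lambda$, so that $D=\varphi'$ is defined by the Einstein relation. The function $\varphi$ is Lipschitz and vanishes on $[\rho_-,\rho_+]$. On $(0,\rho_-)\cup(\rho_+,1)$ it is $C^1$, with $C^{-1}\le\varphi'\le C$.

Let $W^{x,x+e_i}_t$ be the net number of jumps from $x$ to $x+e_i$ up to time $t$. The empirical density and the integrated empirical current are
$$
\<\pi^N_t,f\>=\frac1{N^d}\sum_xf(x/N)\eta_x(t),\qquad
\<W^N_t,F\>=\frac1{N^{d+1}}\sum_{x,i}F_i(x/N)W_t^{x,x+e_i}.
$$
We regard them as linear functionals on trigonometric polynomials, with the topology of pointwise convergence. The pair $Z^N=(W^N,\pi^N)$ then belongs to the corresponding Skorohod space $\mc D$ over $[0,T]$, which is Polish.

Fix a measurable $\gamma:\bb T^d\to[0,1]$ and any sequence of configurations whose empirical densities converge to $\gamma$. Denote by $\bb P^N$ the law of the process started from them. Let $\mf A_\gamma$ be the set of continuous paths $(W,\rho)\in\mc D$ such that $\rho_t$ is a function with values in $[0,1]$, $W_0=0$ and $\rho_t=\gamma-\nabla\cdot W_t$. Suppose that $(W,\rho)\in\mf A_\gamma$, that $j=\partial_tW$ and $\nabla\varphi(\rho)$ are square integrable, and that
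\begin{equation}\label{energy}
\iint\frac{|j|^2+|\nabla\varphi(\rho)|^2}{\sigma(\rho)}<\infty,
\end{equation}
with the convention $0/0=0$. We then set
$$
I(W,\rho)=\frac14\iint\frac{|j+\nabla\varphi(\rho)|^2}{\sigma(\rho)} .
$$
In all other cases $I=+\infty$.

\begin{theorem}\label{t:ldp}
Let $\beta<\beta_c$ or $\beta\ge\beta_0(d)$. The functional $I$ has compact level sets, and for every closed $\mc C\subset\mc D$ and every open $\mc O\subset\mc D$,
$$
\varlimsup_{N\to\infty}\frac1{N^d}\log\bb P^N[Z^N\in\mc C]\le-\inf_{\mc C}I,\qquad
\varliminf_{N\to\infty}\frac1{N^d}\log\bb P^N[Z^N\in\mc O]\ge-\inf_{\mc O}I .
$$
\end{theorem}

The second result identifies \eqref{gk} with the response to a weak field. Given a smooth vector field $E$ on $[0,T]\times\bb T^d$, multiply the rate of the bond $\{x,x+e_i\}$ by $\exp\{E_i(t,x/N)(\eta_x-\eta_{x+e_i})/2N\}$.

\begin{theorem}\label{t:ohm}
Under the driven dynamics the laws of $Z^N$ are tight. Every limit point is concentrated on paths in $\mf A_\gamma$ such that
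$$\partial_tW=-\nabla\varphi(\rho)+\sigma(\rho)E.$$
If $E$ is constant and $\rho_-\le\gamma\le\rho_+$, then $W_t^N\to t\,\sigma(\rho_-)E$ in probability.
\end{theorem}

\section{A weighted Poincar\'e inequality for the pure phases}

\begin{proposition}\label{p:poinc}
Let $\mu$ be a pure phase. There are a constant $C$, a sequence $\epsilon_L\to0$ and, for large $L$, functions $K_L$ of the variables in $\Lambda_{\sqrt L}\setminus\{0\}$ with the following properties. For $1\le i\le d$,
\begin{equation}\label{weights}
0\le K_L\le\sqrt L,\qquad\mu[K_L^2]\le C,\qquad\mu\Big[\sum_{l=1}^L\tau_{le_i}K_L>CL\Big]\le e^{-L^{1/4}}.
\end{equation}
For every measurable $F$ with $|F|\le1$,
\begin{equation}\label{poinc}
\mu\big[\big(F-\mu[F|\mc F_{\Lambda_L^c}]\big)^2\big]\le\sum_{x\in\Lambda_{2L}}\mu\big[\tau_xK_L\,(\nabla_xF)^2\big]+\epsilon_L .
\end{equation}
\end{proposition}

\subsection{The uniqueness region}
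Suppose that $\lambda\ne0$ or $\beta<\beta_c$. The means of $\eta_0$ in $\Lambda_L$ with full and with empty boundary condition then differ by an exponentially small amount; see \cite[Theorem 3.1]{CD} or \cite{O} for $\lambda\neq0$, and \cite{ABF,O} for $\lambda=0$. By the theorem of Martinelli and Olivieri on attractive dynamics \cite{MO}, the infinite volume heat bath Glauber dynamics forgets its initial state exponentially fast. That is, under the monotone coupling, the evolutions of the full and of the empty configuration differ at a given site at time $t$ with probability at most $Ce^{-ct}$.

Let $S_t$ be the semigroup of the heat bath dynamics in $\Lambda_{2L}$ with frozen exterior. It is self-adjoint in $L^2(\mu)$. Take $t=\sqrt L$ and couple two evolutions whose initial states agree outside $\Lambda_L$. By the finite speed of propagation, outside an event of probability $O(e^{-L})$ they agree outside $\Lambda_{3L/2}$, and they coincide with the infinite volume evolutions inside. Hence they differ at time $t$ with probability at most $CL^de^{-ct}$. For $\phi=F-\mu[F|\mc F_{\Lambda_L^c}]$ this gives $\mu[\phi\,S_t\phi]\le CL^de^{-ct}$.

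Let $\mathsf P$ be the spectral projection of minus the generator on $[0,c/2]$. Then
$$\|\mathsf P\phi\|_2^2\le CL^de^{-ct/2},\qquad \|(1-\mathsf P)F\|_2^2\le\frac2c\sum_{x\in\Lambda_{2L}}\|\nabla_xF\|_2^2 .$$
Since $\|\phi\|_2^2=\mu[F\phi]\le\|\mathsf P\phi\|_2+\|\phi\|_2\|(1-\mathsf P)F\|_2$, the proposition holds with $K_L=2/c$.

\subsection{The coexisting phases}
Let now $\lambda=0$ and $\beta\ge\beta_0$. Identify each bond with its dual closed face, and call it broken if its endpoints carry different values. A \emph{contour} $\Gamma$ is a connected union of faces which is the edge boundary $\partial V$ of a finite set $V=V(\Gamma)$. Let $|\Gamma|$ be its number of faces. Then $|V|\le|\Gamma|^d$, and the diameter of $V$ in the supremum norm is at most $|\Gamma|$. There is $c_0=c_0(d)$ such that at most $e^{c_0n}$ contours with $n$ faces meet a given face or satisfy $0\in V$.

Almost surely all connected components of the set of broken faces are contours; we call them the contours of $\eta$. By the Peierls argument, distinct $\Gamma_1,\dots,\Gamma_k$ are all contours of $\eta$ with probability at most $\exp\{-\beta\sum_i|\Gamma_i|\}$. Summing over the families which cover a finite set $B$ of bonds we get, for $\beta_0$ large,
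\begin{equation}\label{peierls}
\mu[\text{all bonds of $B$ are broken}]\le e^{-3\beta|B|/4}\prod_{b\in B}\prod_{\Gamma\ni b}\big(1+e^{-\beta|\Gamma|/4}\big)\le e^{-\beta|B|/2}.
\end{equation}

\smallskip\noindent\emph{Step 1: erasing contours.}
Set $n_L=(\log L)/4c_0$, and let $\mc G$ be the set of contours with $|\Gamma|\le n_L$ and $V\subset\Lambda_{2L}$. Write $\eta^V$ for $\eta$ flipped on $V$. Let $\hat\eta$ be obtained by erasing in this way all the contours of $\eta$ which belong to $\mc G$.

Consider the event that no contour of $\eta$ with $|\Gamma|>n_L$ has $V\cap\Lambda_{2L}\ne\emptyset$. Its complement has probability at most $CL^de^{-(\beta-c_0)n_L}$, which vanishes if $\beta_0$ is large. On this event the contours not in $\mc G$ are far from $\Lambda_L$. Thus two configurations in the event which agree outside $\Lambda_L$ have the same $\hat\eta$. The left side of \eqref{poinc} is therefore at most $\mu[(F-\mu[F|\hat\eta])^2]+o(1)$, uniformly in $F$.

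Given $\hat\eta$, the erased contours form a gas of disjoint elements of $\mc G$ which avoid the contours of $\hat\eta$, with activities $e^{-\beta|\Gamma|}$. As in \cite{FFG}, let each contour die at rate one and each admissible contour be born at rate $e^{-\beta|\Gamma|}$. This dynamics is reversible for the gas. Define the distance between two families as the total number of faces of the contours in their symmetric difference. If the families differ by one contour $\Gamma$, the drift of their distance under the basic coupling is at most
$$
-|\Gamma|+\sum_{\Gamma'\cap\Gamma\ne\emptyset}|\Gamma'|e^{-\beta|\Gamma'|}\le-|\Gamma|/2 .
$$
By path coupling the spectral gap is at least $1/2$ \cite[Chapters 13 and 14]{LP}. Hence
\begin{equation}\label{gas}
\mu\big[(F-\mu[F|\hat\eta])^2\big]\le2\sum_{\Gamma\in\mc G}\mu\Big[\mb 1\{\Gamma\text{ is a contour of }\eta\}\big(F(\eta)-F(\eta^{V})\big)^2\Big].
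\end{equation}

\smallskip\noindent\emph{Step 2: erasing one site at a time.}
For $x\in V$ let $V_x$ be the set of $y\in V$ with $y\ge x$ in the lexicographic order. The set $\{y\ge x\}$ meets every lattice line in an interval. On each line, therefore, $V_x$ has no more connected components than $V$, and so
\begin{equation}\label{sweep}
|\partial V_x|\le|\partial V|=|\Gamma| .
\end{equation}
Let $\Gamma$ be a contour of $\eta$ and $\zeta=\eta^V$. By the Schwarz inequality,
$$(F(\eta)-F(\zeta))^2\le|V|\sum_{x\in V}(\nabla_xF)^2(\zeta^{V_x}).$$
In the term indexed by $x$ change variables from $\eta$ to $\eta'=\zeta^{V_x}$. We have $H(\eta)-H(\zeta)=\beta|\Gamma|$ and $H(\eta')-H(\zeta)\le\beta k$, where $k$ is the number of bonds of $\partial V_x$ broken in $\eta'$. The density of the change of variables is thus at most $e^{-\beta(|\Gamma|-k)}$. By \eqref{sweep} it is at most $e^{-\beta|\Gamma|/2}+\mb 1\{k\ge|\Gamma|/2\}$.

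For $0\in V$, let $\mc E_\Gamma$ be the event that at least $|\Gamma|/2-2d$ bonds of $\partial V_0$ not containing $0$ are broken. Then \eqref{gas} gives \eqref{poinc} with
$$
K_L=2\sum_{\Gamma:\,0\in V,\ |\Gamma|\le n_L}|\Gamma|^d\big(e^{-\beta|\Gamma|/2}+\mb 1_{\mc E_\Gamma}\big).
$$

\smallskip\noindent\emph{Step 3: the weights.}
By the choice of $n_L$ we have $K_L\le Cn_L^{d+1}L^{1/4}\le\sqrt L$. By \eqref{peierls}, $\mu[\mc E_\Gamma]\le2^{|\Gamma|}e^{-\beta(|\Gamma|/4-d)}$, so that $\|K_L\|_2\le C$ if $\beta_0$ is large.

Let $q=\lceil2n_L\rceil+3$. Translates of the events $\mc E_\Gamma$ by sites $x_1,\dots,x_k$ at mutual distance at least $q$ involve disjoint sets of bonds. Hence \eqref{peierls} gives $\mu[\prod_i\tau_{x_i}K_L]\le C_1^k$ for some $C_1\geq 1$. Split $\{1,\dots,L\}$ into residue classes modulo $q$, and let $\Sigma$ be the sum of $\tau_{le_i}K_L$ over one class. Since $e^s\le1+2s$ on $[0,1]$,
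$$\mu\big[e^{\Sigma/\sqrt L}\big]\le(1+2C_1/\sqrt L)^{2L/q}\le e^{4C_1\sqrt L/q}.$$
Thus $\mu[\Sigma>5C_1L/q]\le e^{-\sqrt L/q}$. A union bound over the classes completes the proof of Proposition~\ref{p:poinc}. \qed

\section{Closed forms and the conductivity}

A \emph{form} for $\mu_\rho$ is a family $\omega=(\omega_b)$ of elements of $L^2(\mu_\rho)$ with $\omega_{b+x}=\tau_x\omega_b$ and $\omega_b(\eta^b)=-\omega_b(\eta)$. Forms make up a Hilbert space with inner product
$$\<\omega,\theta\>_\rho=\frac12\sum_{i=1}^d\mu_\rho[c_{b_i}\omega_{b_i}\theta_{b_i}].$$
A form is \emph{closed} if, almost surely, its sum vanishes along every finite sequence of exchanges which returns to the initial configuration. In this case $\omega_{xy}(\eta)$ denotes its sum along any sequence leading from $\eta$ to $\eta^{xy}$. For every box there is then $U\in L^2(\mu_\rho)$ such that $\omega_{xy}=\nabla_{xy}U$ for all $x,y$ in the box.

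Examples of closed forms are $\ell^\xi_{xy}=\xi\cdot(y-x)(\eta_x-\eta_y)$, with $\xi\in\bb R^d$, and the \emph{exact} forms $(dg)_b=\sum_x\nabla_b\tau_xg$, with $g$ local. Formula \eqref{gk} reads $\sigma(\rho)=\inf_g\|\ell^{e_1}+dg\|_\rho^2$.

\subsection{Moving a particle}
The next statement is a version of the moving particle lemma of Spohn and Yau \cite{SY}. We include a proof because we need it conditionally and pathwise. Let $\mathsf L_{xy}$ be the lattice path from $x$ to $y$ which adjusts the coordinates one after the other, starting with the first.

\begin{lemma}\label{l:move}
Let $\nu$ be a pure phase or $m_N$. There is $C=C(d,\beta)$ such that the following hold.

{\rm(a)} Let $e$ be a coordinate vector and let the sites $x_l=x+2le$, $0\le l\le n$, be distinct and non adjacent. Let $\mc A$ be generated by the variables at all other sites. If $\omega$ is a closed form, or $\omega_{xy}=\nabla_{xy}F$, then
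$$\nu[\omega_{x_0x_n}^2|\mc A]\le Cn\sum_{l<n}\nu[\omega^2_{x_lx_{l+1}}|\mc A].$$

{\rm(b)} For all $x,y,\eta$ one can choose a sequence $\eta=\eta^{(0)},\dots,\eta^{(k)}=\eta^{xy}$, with $k\le C|x-y|$, whose $j$-th step is an exchange along a bond $b^{(j)}$ of $\mathsf L_{xy}$, in such a way that for every bond $b$ and every $F\ge0$
$$\nu\Big[\sum_{j:\,b^{(j)}=b}F(\eta^{(j-1)})\Big]\le C\nu[F].$$
\end{lemma}

\begin{proof}
Given $\mc A$, the energy is $\sum_l\phi_l\eta_{x_l}$ up to a constant, and the fields $\phi_l$ take at most $2d+1$ values. We claim that if $\phi$ takes at most $r$ values on $\{i,\dots,j\}$, then the transposition $(i\;j)$ is a product of transpositions $(l\;\,l+1)$, $i\le l<j$, with the following properties. The product depends only on $\phi$, each factor occurs at most $C_r$ times, and each partial product changes the energy by at most $C_r$.

We argue by induction on $r$. Let $i=i_0<\dots<i_s$ be the indices at which $\phi=\phi_i$. The transposition $(i\;i_s)$ is a product of the $(i_q\;i_{q+1})$, each used at most twice, and these preserve the energy. Each $(i_q\;i_{q+1})$ is a product of at most five factors, which are adjacent transpositions or equal to $(i_q+1\;\;i_{q+1}-1)$. Likewise $(i\;j)$ is a product of at most five factors among $(i\;i_s)$, $(i_s\;\,i_s+1)$ and $(i_s+1\;\,j)$. On the disjoint intervals $[i_q+1,i_{q+1}-1]$ and $[i_s+1,j]$ the field takes at most $r-1$ values. A single transposition changes the energy by a bounded amount, so the claim follows.

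Given $\mc A$, every partial product is a bijection with bounded density. Together with the Schwarz inequality this proves (a). For (b), write the exchange of $x$ and $y$ as a product of a bounded number of bond exchanges and of exchanges of the type in (a). Then write each $(x_l\;x_{l+1})$ as three bond exchanges.
\end{proof}

\subsection{The slope of a closed form}
Call a site \emph{free} if its $2d$ neighbors are empty. Under $\mu_\rho$, given all other variables, a free site is occupied with probability
$$p=p(\rho)=\big(1+e^{2d\beta-\lambda(\rho)}\big)^{-1}.$$
Set $p(0)=0$ and $p(1)=1$. Note that $p(1-p)$ is comparable to $\chi$.

Fix a coordinate vector $e$. Let $z$ be the first free site among $0,-2e,-4e,\dots$, and $z'$ the first among $2e,4e,\dots$. Let $\mc B_M$ be the event that both are within distance $2M$ of the origin. For a closed form $\omega$ set
$$Y_M(\omega)=\mb 1_{\mc B_M}\,\eta_z(1-\eta_{z'})\,\omega_{zz'}/|z'-z| .$$

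\begin{lemma}\label{l:slope}
Let $\mu=\mu_\rho$ be a pure phase and $\omega$ a closed form. There is a vector $\xi$, the \emph{slope} of $\omega$, such that for every coordinate vector $e$
\begin{equation}\label{slope}
n^{-1}(\omega-\ell^\xi)_{0,ne}\to0\quad\text{in }L^1(\mu).
\end{equation}
Moreover, with $C=C(d,\beta,c_b)$,
\begin{equation}\label{slope2}
\chi(\rho)|\xi|^2\le C\|\omega\|^2_\rho,\qquad
\big|\mu[Y_M(\omega)]-p(1-p)\,\xi\cdot e\big|\le C\|\omega\|_\rho\,\mu[\mc B_M^c]^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{l:move}, $\|\omega_{xy}\|_2\le C|x-y|\,\|\omega\|_\rho$. For empty sites $x,y$ let $F(x,y)=\omega_{xy}(\eta^x)$. Since $\omega$ is closed, $F(x,y)+F(y,y')=F(x,y')$. Let $X=(1-\eta_0)F(0,y)$, where $y$ is the first empty site among $e,2e,\dots$. As $|y|$ has exponential tails, $X$ is integrable. When $0$ and $ne$ are empty, $F(0,ne)=\sum_{l=0}^{n-1}\tau_{le}X$. Flips have bounded density, so the ergodic theorem gives \eqref{slope} in probability, with $\xi\cdot e=\mu[X]$. The $L^2$ bound then gives convergence in $L^1$. It also gives the first inequality in \eqref{slope2}, because $\|\eta_0-\eta_{ne}\|_2^2\to2\chi(\rho)$.

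Let $\mc A$ be generated by the variables outside $2\bb Ze$. The exchange of two free sites $x,y\in2\bb Ze$ preserves $\mu[\,\cdot\,|\mc A]$. With $U$ a primitive of $\omega$ in a large box, it follows that
$$G(x,y):=\mu[\eta_x(1-\eta_y)\omega_{xy}|\mc A]=\mu[(\eta_y-\eta_x)U|\mc A].$$
Thus $G$ is additive as well. Let $Y=G(z,z')/|z'-z|$. By Lemma~\ref{l:move}(a), $Y^2$ is at most $C$ times the average of $\mu[\omega^2_{x,x+2e}|\mc A]$ over the sites $x\in2\bb Ze$ with $z\le x<z'$. By stationarity, $\mu[Y^2]\le C\|\omega\|_\rho^2$.

The event that $0$ and $2ne$ are free has probability bounded below, and on it $G(0,2ne)=2\sum_{l=0}^{n-1}\tau_{2le}Y$. Dividing by $2n$ and using \eqref{slope}, we find $\mu[Y]=p(1-p)\,\xi\cdot e$. Since $\mu[Y_M(\omega)]=\mu[Y\mb 1_{\mc B_M}]$, the second inequality follows.
\end{proof}

The slope is thus a continuous linear functional on the closed forms, and it vanishes on the exact ones.

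\subsection{Varadhan's decomposition}

\begin{theorem}\label{t:closed}
Let $\mu=\mu_\rho$ be a pure phase, possibly $\mu_{\rho_-}$ or $\mu_{\rho_+}$. If $\omega$ is a closed form of slope $\xi$, then $\omega-\ell^\xi$ is a limit of exact forms.
\end{theorem}

We may assume that $\xi=0$, and we do so throughout this subsection. Constants may depend on $\mu$ and $\omega$.

\begin{lemma}\label{l:sub}
We have $\mu[K_L(|\omega_{0y}|\wedge L^d)^2]=o(L^2)$, uniformly over $y\in\Lambda_{7L}$ with $y_1\ge L$.
\end{lemma}

\begin{proof}
Let $x=(\lfloor\sqrt L\rfloor+1)e_1$ and write $(0\;y)=(0\;x)(x\;y)(0\;x)$. These transpositions have bounded density and do not change $K_L$. Moreover $\mu[K_L\omega_{0x}^2]\le CL^{3/2}$. It is therefore enough to prove the estimate for $\omega_{xy}$.

Fix $M$ and set $\Psi_b=(|\omega_b|-M)_+\wedge L^d$. With the sequence of Lemma~\ref{l:move}(b),
$$|\omega_{xy}|\wedge L^d\le|\omega_{xy}|\wedge CML+\sum_j\Psi_{b^{(j)}}(\eta^{(j-1)}).$$
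The transposition $(x\;y)$ is a product of at most $2d$ transpositions along lattice lines. By \eqref{slope}, $\omega_{xy}/L$ therefore tends to zero in probability, uniformly in $y$. As $K_L$ is bounded in $L^2$, the first term contributes $o(L^2)$.

The function $K_L$ does not depend on the sites of $\mathsf L_{xy}$. The second term thus contributes at most
$$CL\sum_{b\in\mathsf L_{xy}}\mu[K_L\Psi_b^2]=CL\sum_{i=1}^d\mu\Big[\Psi_{b_i}^2\sum_{v:\,b_i+v\in\mathsf L_{xy}}\tau_{-v}K_L\Big].$$
The inner sum runs over a segment of length at most $7L$. By \eqref{weights} the whole expression is at most $CL^2\sum_i\mu[(|\omega_{b_i}|-M)_+^2]+o(1)$. Let $M\to\infty$.
\end{proof}

\begin{lemma}\label{l:prim}
There are functions $w_L$ such that $\|w_L\|_\infty=o(L^{1+d/2})$ and
$$\max_{b\subset\Lambda_L}\|\nabla_bw_L-\omega_b\|_2\to0 .$$
\end{lemma}

\begin{proof}
\emph{The reservoir.} Let $R=(4Le_1+\Lambda_L)\cap2\bb Z^d$ and $s=\lfloor c_1L^d\rfloor$. If $c_1>0$ is small, the event $\mc G$ that $R$ contains at least $s$ free sites has probability tending to one. On $\mc G$ let $S$ consist of the first $s$ of them. Given the configuration outside $R$, the variables in $R$ are independent, and those in $S$ are Bernoulli with parameter $p$.

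Fix $M\geq1$ and set
$$n(\eta)=\sum_{x\in\Lambda_{2L}}\eta_x-\lfloor\rho|\Lambda_{2L}|\rfloor,\qquad\mc G_M=\mc G\cap\{|n|\le3ML^{d/2}\}.$$
Choose uniformly at random an integer $\iota\in[1,L^{d/2}]$ and a permutation of $\{1,\dots,s\}$, which we use to order $S$. Denote by $\mb E$ the expectation over these choices. For $\eta\in\mc G_M$ let $\Theta\eta$ agree with $\eta$ outside $S$ and have, in $S$, exactly the first $\lfloor ps\rfloor+\iota-n(\eta)$ sites occupied. By the local limit theorem for the binomial law, for large $L$,
\begin{equation}\label{dom}
\mb E\,\mu[\mb 1_{\mc G_M}F(\Theta\eta)]\le C_M\,\mu[F]\qquad\text{for all }F\ge0 .
\end{equation}

Let $U$ be a primitive of $\omega$ in $\Lambda_{5L}$, and let $u=\mb 1_{\mc G_M}\,U\circ\Theta$. For $b\subset\Lambda_L$ we have $\nabla_bu=\mb 1_{\mc G_M}\,\omega_b\circ\Theta$. Approximating $\omega_b$ by a local function and using \eqref{dom}, we get
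\begin{equation}\label{exch}
\max_{b\subset\Lambda_L}\mb E\,\mu\big[(\nabla_bu-\mb 1_{\mc G_M}\omega_b)^2\big]\to0 .
\end{equation}

Next let $x\in\Lambda_{2L}$ and $\eta,\eta^x\in\mc G_M$. Then $\Theta(\eta^x)=(\Theta\eta)^{xy}$, where $y$ is the last occupied site of $S$ if $\eta_x=0$, and the first empty one if $\eta_x=1$. Hence $\nabla_xu=\omega_{xy}\circ\Theta$. Given $\eta$ and $\Theta\eta$, the site $y$ is uniform in a subset of $R$ with at least $L^d/C$ elements. The map $\Theta$ does not change $\tau_xK_L$. By \eqref{dom} and Lemma~\ref{l:sub}, uniformly in $x$,
\begin{equation}\label{flip}
\mb E\,\mu\big[\mb 1\{\eta,\eta^x\in\mc G_M\}\,\tau_xK_L\,(|\nabla_xu|\wedge L^d)^2\big]=o(L^2).
\end{equation}

\emph{Fluctuations of $u$.} Set $r=L^{1+d/2}/M$ and
$$\kappa=\mb 1_{\mc G}\,\Big(1\wedge\big(2-|n|/(ML^{d/2})\big)_+\Big).$$
By (E2), $\mu[\kappa\ne1]\le CM^{-2}+o(1)$. Also $|\nabla_x\kappa|\le M^{-1}L^{-d/2}$ for $x\in\Lambda_{2L}$. Apply \eqref{poinc} to the real and imaginary parts of $F_t=\kappa e^{itu/r}$, $0\le t\le4$. Let $\eta'$ be obtained from $\eta$ by resampling $\Lambda_L$ given its exterior. By \eqref{flip},
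$$\mb E\,\mu\big[|F_t(\eta)-F_t(\eta')|^2\big]\le CM^{-2}+o(1),$$
with $C$ independent of $M$. Since $\int_0^4|e^{itv}-1|^2dt\ge4$ for $|v|\ge1/2$, the probability that $|u(\eta)-u(\eta')|>r/2$ is at most $CM^{-2}+o(1)$. Let $\hat u$ be a conditional median of $u$ given $\mc F_{\Lambda_L^c}$. By the symmetrization inequality, the same bound holds for the probability that $|u-\hat u|>r/2$.

\emph{Truncation.} Let $\tilde w$ be $\kappa$ times the truncation of $u-\hat u$ at $\pm r$. For $b\subset\Lambda_L$ we always have $|\nabla_b\tilde w|\le|\nabla_bu|$. Moreover $\nabla_b\tilde w=\nabla_bu$ when $\kappa=1$, $|u-\hat u|\le r/2$ and $|\nabla_bu|\le r/2$. These conditions fail with probability at most $CM^{-2}+o(1)$. By \eqref{exch} and the integrability of $\omega_b^2$, the function $w=\mb E\,\tilde w$ satisfies
$$\lim_{M\to\infty}\varlimsup_{L\to\infty}\max_{b\subset\Lambda_L}\|\nabla_bw-\omega_b\|_2=0 .$$
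Since $|w|\le L^{1+d/2}/M$, it remains to let $M$ diverge slowly with $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:closed}]
Let $\theta$ be a form orthogonal to all exact forms. We must show that $\<\theta,\omega\>_\rho=0$. Let $w=w_L$ be given by Lemma~\ref{l:prim}. For a finite set $S$ define
\begin{gather*}
w_S=\mu[w|\mc F_S],\qquad S^y=S\cup(y+\Lambda_2),\qquad\partial_* S=\{y\in S:S^y\ne S\},\\
\Delta_y(S)=\|w_{S^y}-w_S\|_2^2=\|w_{S^y}\|_2^2-\|w_S\|_2^2 .
\end{gather*}
We claim that for large $L$ there is a set $S$ such that
\begin{equation}\label{goodS}
\Lambda_{L/2}\subset S\subset\Lambda_{L-2},\qquad|\partial_* S|\le CL^{d-1},\qquad\sum_{y\in\partial_* S}\Delta_y(S)\le\frac CL\|w\|_2^2 .
\end{equation}
To see this, start from $S_0=\Lambda_{L/2}$ and let $S$ jump to $S^y$ at rate one for each $y\in\partial_* S$. Stop at the first time $\tau$ at which $S_t\not\subset\Lambda_{L-2}$. The mean of $\sum_{x\in S_t}e^{|x|_\infty}$ grows at most like $e^{Ct}$, whence $\mb E\,\tau\ge L/C$. Each site triggers at most one jump, and $\|w_S\|_2\le\|w\|_2$. By Dynkin's formula,
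$$\mb E\int_0^\tau|\partial_* S_t|\,dt\le|\Lambda_L|,\qquad\mb E\int_0^\tau\sum_{y\in\partial_* S_t}\Delta_y(S_t)\,dt\le\|w\|_2^2 .$$
Some value of $S_t$ must then satisfy \eqref{goodS}.

The function $w_S$ is local, so that
\begin{equation}\label{orth}
0=2\<\theta,dw_S\>_\rho=\sum_{b\cap S\ne\emptyset}\mu[c_b\theta_b\nabla_bw_S].
\end{equation}
If $y\in b$, then $\nabla_b$ commutes with the conditional expectation on any set containing $y+\Lambda_2$. Fix $k\ge2$. For the bonds having an endpoint $y$ with $y+\Lambda_k\subset S$ we thus have $\|\nabla_bw_S-\omega_b\|_2\le\delta_k+o(1)$, where $\delta_k\to0$ by martingale convergence. There are at most $C_k|\partial_* S|$ other bonds in \eqref{orth}. For such a bond, with endpoint $y\in S$, comparison with $w_{S^y}$ gives
$$\|\nabla_bw_S\|_2\le\|\nabla_bw\|_2+C\Delta_y(S)^{1/2},$$
and $\Delta_y(S)=0$ unless $y\in\partial_* S$. By \eqref{goodS}, \eqref{orth} and the Schwarz inequality,
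$$|S|\,|\<\theta,\omega\>_\rho|\le C(\delta_k+o(1))L^d+C_kL^{d-1}+CL^{d/2-1}\|w\|_2 .$$
The last term is $o(L^d)$. Divide by $L^d$, then let $L\to\infty$ and $k\to\infty$.
\end{proof}

\subsection{The conductivity}
For a pure phase let $h^i_\rho$ be the projection of $\ell^{e_i}$ on the orthogonal complement of the exact forms. It is closed and has slope $e_i$. For $\rho_-<\rho<\rho_+$ let $h^i_\rho$ be the form which equals $h^i_{\rho_\pm}$ almost surely under $\mu_{\rho_\pm}$. For $\rho\in\{0,1\}$ all forms vanish. By the lattice symmetries, for every $\rho\in[0,1]$,
\begin{equation}\label{hh}
\<h_\rho^i,h_\rho^k\>_\rho=\<\ell^{e_i},h_\rho^k\>_\rho=\sigma(\rho)\,\delta_{ik}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{p:sigma}]
The choice $g=0$ gives $\sigma\le C\chi$, and \eqref{slope2} applied to $h^1_\rho$ gives $\chi\le C\sigma$. It remains to consider densities of pure phases $\rho_n\to\rho\in(0,1)$. By \eqref{gk} and (E1), $\varlimsup\sigma(\rho_n)\le\sigma(\rho)$.

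Conversely, pass to a subsequence along which $\sigma(\rho_n)$ tends to its lower limit and the signed measures $(h^1_{\rho_n})_b\,\mu_{\rho_n}$ converge weakly. The limits are $\omega_b\,\mu_\rho$, where $\omega$ is a form with $\|\omega\|_\rho^2\le\varliminf\sigma(\rho_n)$.

Under a Gibbs measure, the density of a finite permutation of the sites is a local function which does not depend on the phase. Consequently, closedness is expressed by relations $\sum_b\mu[F_b\omega_b]=0$, each involving finitely many local functions $F_b$ independent of the phase. The quantity $\mu[Y_M(\omega)]$ is a sum of the same type. It follows that $\omega$ is closed and, by \eqref{slope2}, that its slope is $e_1$. By Theorem~\ref{t:closed}, $\sigma(\rho)\le\|\omega\|_\rho^2$.
\end{proof}

\begin{lemma}\label{l:corr}
For $\epsilon>0$ there are local functions $g^1,\dots,g^d$ such that
$$\sup_{0\le\rho\le1}\|\ell^{e_i}+dg^i-h^i_\rho\|_\rho\le\epsilon .$$
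If $\vartheta\in C([0,1])$ is constant on $[\rho_-,\rho_+]$, there are local forms $a^i$ such that $\sup_\rho\|a^i-\vartheta(\rho)h^i_\rho\|_\rho\le\epsilon$.
\end{lemma}

\begin{proof}
It suffices to consider $\rho$ in the compact set $\mc P=[0,\rho_-]\cup[\rho_+,1]$. There
$$\|\ell^{e_i}+dg-h^i_\rho\|_\rho^2=\|\ell^{e_i}+dg\|_\rho^2-\sigma(\rho)$$
is continuous in $\rho$. Hence there are finitely many local functions $g_k$ and smooth functions $\kappa_k\ge0$, with $\sum_k\kappa_k=1$ on $\mc P$, such that $\|\ell^{e_i}+dg_k-h^i_\rho\|_\rho<\epsilon/2$ whenever $\rho\in\mc P$ and $\kappa_k(\rho)>0$.

Set $g^i=\sum_k\kappa_k(\bar\eta_n)g_k$. An exchange changes $\tau_x\bar\eta_n$ by $O(n^{-d})$, and only for $O(n^{d-1})$ sites $x$. Therefore $(dg^i)_{b_j}=\sum_k\kappa_k(\bar\eta_n)(dg_k)_{b_j}+O(1/n)$. By (E2), $\bar\eta_n\to\rho$ in probability uniformly on $\mc P$, which proves the first claim. For the second take $a^i_{b_j}=\vartheta(\bar\eta_{n'})(\ell^{e_i}+dg^i)_{b_j}$, with $g^i$ sufficiently accurate and then $n'$ large.
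\end{proof}

\section{Large deviations for the empirical current}

We denote by $B_\delta(z)$ the open balls of $\mc D$ and by $\mc H(\cdot|\cdot)$ the relative entropy. Both bounds are obtained from the entropy of measures concentrating on a single path, as in \cite{M}.

\subsection{Exponential tightness}

\begin{lemma}\label{l:tight}
The laws of $Z^N$ under $\bb P^N$ are exponentially tight at speed $N^d$. If $z\notin\mf A_\gamma$, then $\lim_{\delta\to0}\varlimsup_NN^{-d}\log\bb P^N[Z^N\in B_\delta(z)]=-\infty$.
\end{lemma}

\begin{proof}
Let $J_t=N^{-d-1}\sum_{x,i}G_{x,i}W_t^{x,x+e_i}$ with $|G_{x,i}|\le1$, and start first from $m_N$. Let $M_t$ be the martingale obtained by compensating $J_t$, and let $\hat M_t$ be the same functional of the path reversed at time $T$. The current is odd under time reversal, while its drift is a function of the configuration. This gives the forward--backward decomposition $2J_t=M_t-(\hat M_T-\hat M_{T-t})$.

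For $|\alpha|\le N$ the process $\exp\{\alpha N^dM_t-C\alpha^2N^dt\}$ is a supermartingale, and by reversibility the same holds for $\hat M$. Every configuration has $m_N$-probability at least $e^{-CN^d}$. For fixed $r>0$ and $\delta\in(0,T]$, Doob's inequality therefore yields
$$\varlimsup_{N\to\infty}\frac1{N^d}\log\bb P^N\Big[\sup_{|t-s|\le\delta}|J_t-J_s|>r\Big]\le C-\frac{r^2}{C\delta},$$
uniformly in $G$. Both $\<W_t^N,F\>$ and $\<\pi_t^N-\pi_0^N,f\>$ are bounded multiples of such processes. Moreover $\<\pi_t^N-\pi^N_0,f\>-\<W^N_t,\nabla f\>$ is $O(1/N)$ times such a process. The lemma follows as in \cite[\S10.4]{KL}.
\end{proof}

\subsection{Local equilibrium and Fick's law}
Let $z=(W,\rho)\in\mf A_\gamma$. We say that path measures $\bb Q^N$, possibly defined only along a subsequence, \emph{concentrate on $z$} if $\mc H(\bb Q^N|\bb P^N)\le CN^d$ and $\bb Q^N[Z^N\in B_{\delta_N}(z)]=1$ for some $\delta_N\to0$.

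A \emph{test field} $F(t,u)$ is a vector valued trigonometric polynomial in $u$ with smooth coefficients in $t$. Let $\epsilon$ and $g^i$ be as in Lemma~\ref{l:corr}. For $b=\{x,x+e_k\}$ set
$$A^F_b(t,\eta)=F_k(t,x/N)(\eta_x-\eta_{x+e_k})+\nabla_b\sum_{y,i}F_i(t,y/N)\,\tau_yg^i .$$
This function is odd under $\eta\mapsto\eta^b$, and
\begin{equation}\label{AF}
A_b^F=\sum_iF_i(t,x/N)(\ell^{e_i}+dg^i)_b+O(1/N).
\end{equation}
The second term in its definition telescopes along a trajectory. Summing over the jumps in $[0,T]$, with $A_b^F$ evaluated just before each jump, we get
\begin{equation}\label{jumps}
\frac1{N^{d+1}}\sum_{\rm jumps}A^F_b=\int_0^T\<dW^N_t,F_t\>+O(1/N).
\end{equation}
After an integration by parts in time we see that the right side converges to $\int_0^T\<dW_t,F_t\>$, uniformly on $B_{\delta_N}(z)$.

\begin{proposition}\label{p:fick}
Let $\bb Q^N$ concentrate on $(W,\rho)$. Then:

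{\rm(i)} For continuous $\phi$ and local $G$,
$$\bb Q^N\Big[\int_0^T\frac{dt}{N^d}\sum_x\phi(t,x/N)\,\tau_xG(\eta(t))\Big]\to\iint\phi\,\mu_{\rho}[G].$$

{\rm(ii)} $\varphi(\rho)\in L^2(0,T;H^1)$ and $\iint|\nabla\varphi(\rho)|^2/\sigma(\rho)<\infty$.

{\rm(iii)} For every test field $F$, with $C$ independent of $\epsilon$,
$$\varlimsup_{N\to\infty}\Big|\bb Q^N\Big[N^{1-d}\int_0^T\sum_bc_bA_b^F\,dt\Big]+\iint F\cdot\nabla\varphi(\rho)\Big|\le C\epsilon .$$
\end{proposition}

\begin{proof}
We may pass to subsequences. Let $f_t$ be the density of the law of $\eta(t)$ under $\bb Q^N$ with respect to $m=m_N$.

\smallskip\noindent\emph{Step 1: the Dirichlet form.}
The entropy being finite, the mean number of jumps defines a finite absolutely continuous measure on $[0,T]$. Hence $t\mapsto f_t$ is absolutely continuous. Let $V_t=\frac12\log(f_t+\delta)$. The entropy inequality, applied to the exponential martingale of $V$, gives
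$$\mc H(\bb Q^N|\bb P^N)\ge m[f_TV_T]-m[f_0V_0]-\int_0^Tm\big[f_t\,e^{-V_t}(\partial_t+L_N)e^{V_t}\big]dt .$$
The term $m[f_t\partial_tV_t]$ is the derivative of $-\frac\delta2m[\log(f_t+\delta)]$, so its integral vanishes as $\delta\to0$. Using reversibility and $0\le m[f\log f]\le CN^d$, we obtain in this limit
\begin{equation}\label{dir}
N^{2-d}\int_0^T\sum_bm\big[(\nabla_b\sqrt{f_t})^2\big]dt\le C .
\end{equation}

\smallskip\noindent\emph{Step 2: local limits.}
Extend configurations periodically. For continuous $\Psi(t,u,\eta)$ define
\begin{align*}
\nu_N(\Psi)&=N^{-d}\int_0^T\sum_xm[\Psi(t,x/N,\tau_x\eta)f_t]\,dt,\\
\Omega^b_N(\Psi)&=N^{1-d}\int_0^T\sum_xm[\Psi(t,x/N,\tau_x\eta)\nabla_{b+x}f_t]\,dt .
\end{align*}
Since $\nabla_bf=2\sqrt f\,\nabla_b\sqrt f+(\nabla_b\sqrt f)^2$, \eqref{dir} gives
\begin{equation}\label{tv}
|\Omega_N^b(\Psi)|\le C\nu_N(\Psi^2)^{1/2}+C\|\Psi\|_\infty/N .
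\end{equation}
Along a subsequence, therefore, $\nu_N\to\nu=dt\,du\,\nu_{t,u}$ and $\Omega_N^b\to\omega_b\,\nu$, with $\omega_b\in L^2(\nu)$. For almost every $(t,u)$ the measure $\nu_{t,u}$ is translation invariant with density $\rho(t,u)$, and $\omega_{b+x}=\tau_x\omega_b$. Since $\Omega_N^b/N\to0$, the measure $\nu_{t,u}$ satisfies the hypothesis of (E3).

Let $\Sigma$ be a product of exchanges along the bonds $b^{(1)},\dots,b^{(k)}$, with partial products $\Sigma_j$. Then $f\circ\Sigma-f=\sum_j(\nabla_{b^{(j)}}f)\circ\Sigma_{j-1}$. Each $\Sigma_j$ has the same local density under $m$ and under $\nu_{t,u}$. Hence the analogue of $\Omega^b_N$ built from $f\circ\Sigma-f$ converges to $(\sum_j\omega_{b^{(j)}}\circ\Sigma_{j-1})\,\nu$. As $f\circ\Sigma-f$ vanishes on the cylinder set $\{\Sigma\eta=\eta\}$, we conclude that $\omega$ is a closed form for almost every $(t,u)$.

\smallskip\noindent\emph{Step 3: two blocks.}
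As in \cite{R}, we compare chemical potentials rather than densities. Set
$$\alpha_x=\eta_x\exp\Big\{-2\beta\sum_{|y-x|=1}\eta_y\Big\},\qquad X_{xy}=\alpha_x(1-\eta_y)-\alpha_y(1-\eta_x).$$
For $x\ne y$ and any $G$, a change of variables gives $m[X_{xy}G]=-m[\alpha_x(1-\eta_y)\nabla_{xy}G]$.

For $|x-y|_\infty>2n+2$ let $\bar X$ be the average of $X_{x'y'}$ over $x'\in x+\Lambda_n$ and $y'\in y+\Lambda_n$. Apply the identity with $G=\bar Xf$. Since $|\nabla_{x'y'}\bar X|\le Cn^{-d}$, the Schwarz inequality gives
$$m[\bar X^2f]\le Cn^{-d}+C\operatorname*{Av}_{x',y'}m\big[(\nabla_{x'y'}\sqrt f)^2\big].$$
Let $\bar\alpha_n$ be the average of $\alpha$ over $\Lambda_n$, and $P_n=\bar\alpha_n/(\bar\alpha_n+1-\bar\eta_n)$. The denominator is bounded below, so $|\tau_xP_n-\tau_yP_n|\le C|\bar X|$. By Lemma~\ref{l:move}(b) and \eqref{dir}, for $2n+2<|y|_\infty\le N/4$,
\begin{equation}\label{2b}
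N^{-d}\int_0^T\sum_xm\big[(\tau_xP_n-\tau_{x+y}P_n)^2f_t\big]dt\le Cn^{-d}+C|y|^2/N^2 .
\end{equation}

In a pure phase $\mu_r$, and for $r\in\{0,1\}$, we have $P_n\to p(r)$. By (E3) we may thus replace $P_n$ by $p(\bar\eta_n)$ in \eqref{2b}, with an error which vanishes as $N\to\infty$ and then $n\to\infty$. The function $p$ is continuous and monotone. By compactness, for each $\kappa>0$ there is $C_\kappa$ such that every probability $\pi$ on $[0,1]$, with mean $\bar\pi$, satisfies
$$\pi[(p-p(\bar\pi))^2]\le\kappa+C_\kappa\operatorname{Var}_\pi(p).$$
Apply this to the empirical law of $\tau_y\bar\eta_n$, $y\in x+\Lambda_{\delta N}$. Its mean converges to the average of $\rho_t$ over the corresponding macroscopic cube. Let $N\to\infty$, $n\to\infty$, $\delta\to0$ and $\kappa\to0$, in this order. We find that almost every ergodic component $\mu_r$ of $\nu_{t,u}$ has $p(r)=p(\rho(t,u))$.

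Hence $\nu_{t,u}=\mu_{\rho(t,u)}$, which is (i). By Jensen's inequality, \eqref{2b} also yields $\iint|p(\rho(t,u+v))-p(\rho(t,u))|^2\le C|v|^2$ for small $v$. Thus $p(\rho)\in L^2(0,T;H^1)$.

\smallskip\noindent\emph{Step 4: the slope of $\omega$.}
Where $0<\rho(t,u)<1$, let $\xi(t,u)$ be the slope of $\omega$. If $\mu_\rho$ is a mixture, $\xi$ denotes the corresponding convex combination of the slopes in the two phases. We claim that
\begin{equation}\label{grad}
\nabla p(\rho)=p(1-p)\,\xi\qquad\text{a.e.\ on }\{0<\rho<1\}.
\end{equation}
Fix $e=e_i$ and work in the region $0<u_i<1$. Split the sites with $0\le x_i\le N-2$ into maximal progressions of step $2e$. For $x$ in a progression, let $\mc A_x$ be generated by the variables outside that progression. On each progression define $\Pi_x$ by interpolating linearly between the occupation variables of consecutive free sites. Extend it as a constant before the first free site and after the last, and set $\Pi=0$ if there is none.

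Let $R_x=N(\Pi_{x+2e}-\Pi_x)/2$. It vanishes unless $z\le x<z'$ for two consecutive free sites $z,z'$. In that case
\begin{equation}\label{Rx}
m[R_xf|\mc A_x]=\frac N{|z'-z|}\,m[\eta_z(1-\eta_{z'})\nabla_{zz'}f\,|\mc A_x].
\end{equation}
By Lemma~\ref{l:move}(a), the square of \eqref{Rx} is at most $CN^2m[f|\mc A_x]$ times the average of $m[(\nabla_{y,y+2e}\sqrt f)^2|\mc A_x]$ over the sites $z\le y<z'$ of the progression. Summing over $x$ and using \eqref{dir}, we get for all $\mc A_x$-measurable functions $\phi_x(t,\eta)$
\begin{equation}\label{Rb}
\Big|\int_0^T\frac{dt}{N^d}\sum_xm[\phi_xR_xf_t]\Big|^2\le C\int_0^T\frac{dt}{N^d}\sum_xm[\phi_x^2f_t].
\end{equation}
In particular, as functions of $(t,x/N)$, the means $m[\Pi_xf_t]$ and $m[R_xf_t]$ have weak limits $\bar\Pi$ and $\bar R$ in $L^2$, and $\partial_i\bar\Pi=\bar R$.

The event $\tau_x\eta\in\mc B_M$ is $\mc A_x$-measurable, and $\Pi_x$ is a local function on it. By (i), $|\bar\Pi-p(\rho)|\le\mu_\rho[\mc B_M^c]$. By \eqref{Rx} and Step 2, this event contributes $\mu_\rho[Y_M(\omega)]$ to $\bar R$. Hence \eqref{Rb} gives
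$$\Big|\iint\phi\,\big(\bar R-\mu_\rho[Y_M(\omega)]\big)\Big|^2\le C\iint\phi^2\mu_\rho[\mc B_M^c],$$
first for continuous $\phi$ supported in our region, and then for all bounded $\phi$. Let $M\to\infty$ and use \eqref{slope2}. On $\{0<\rho<1\}$ we obtain $\bar\Pi=p(\rho)$ and $\bar R=p(1-p)\xi_i$. Two functions with square integrable derivative $\partial_i$ have the same derivative almost everywhere on the set where they coincide. This proves \eqref{grad}.

\smallskip\noindent\emph{Step 5: conclusion.}
We have $d\varphi/dp=\sigma/p(1-p)$, which is bounded and continuous for $p\in(0,1)$. So $\varphi(\rho)\in L^2(0,T;H^1)$, and $\nabla\varphi(\rho)=\sigma(\rho)\xi$ on $\{0<\rho<1\}$. Apply Theorem~\ref{t:closed} and \eqref{hh} in each pure component of $\mu_\rho$, and recall that $\sigma(\rho_-)=\sigma(\rho_+)$. This gives
\begin{equation}\label{fick}
\<\omega,h^i_\rho\>_\rho=\partial_i\varphi(\rho)\qquad\text{a.e.},
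\end{equation}
both sides being zero where $\rho\in\{0,1\}$. Statement (ii) follows from Bessel's inequality.

Finally, by reversibility, $m[c_bA_b^Ff]=-\frac12m[c_bA_b^F\nabla_bf]$. By \eqref{AF} and \eqref{tv}, the expectation in (iii) converges to $-\sum_i\iint F_i\<\omega,\ell^{e_i}+dg^i\>_\rho$. Statement (iii) now follows from \eqref{fick} and Lemma~\ref{l:corr}.
\end{proof}

\subsection{The upper bound}
We prove that for every $z\in\mc D$,
\begin{equation}\label{ub}
-K:=\lim_{\delta\to0}\varlimsup_{N\to\infty}\frac1{N^d}\log\bb P^N[Z^N\in B_\delta(z)]\le-I(z).
\end{equation}
We may assume $K<\infty$, so that $z=(W,\rho)\in\mf A_\gamma$. Let $\bb Q^N$ be $\bb P^N$ conditioned on $Z^N\in B_{\delta_N}(z)$. Along a suitable subsequence, and for a suitable $\delta_N\to0$, we have $N^{-d}\mc H(\bb Q^N|\bb P^N)\to K$. Apply the entropy inequality to the mean one martingale
$$\exp\Big\{\sum_{\rm jumps}\frac{A_b^F}N-N^2\int_0^T\sum_bc_b\big(e^{A_b^F/N}-1\big)dt\Big\}.$$
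Expand the inner exponential to second order and use \eqref{jumps} and Proposition~\ref{p:fick}. Letting $\epsilon\to0$, we obtain from \eqref{hh}
$$\int_0^T\<dW_t,F_t\>+\iint F\cdot\nabla\varphi(\rho)-\iint\sigma(\rho)|F|^2\le K$$
for every test field. By the Riesz theorem, $\partial_tW+\nabla\varphi(\rho)=\sigma(\rho)E$ for some $E$ with $\frac14\iint\sigma(\rho)|E|^2\le K$. By Proposition~\ref{p:fick}(ii), condition \eqref{energy} holds. Hence $I(z)\le K$.

\subsection{Weakly asymmetric dynamics}
Let $\mb a(t,u)=\sum_iG_i(t,u)a^i$, with $G_i$ smooth and $a^i$ local forms. For $b=\{x,x+e_k\}$ set $A_b=\mb a_b(t,x/N)$. Let $\bb P^N_{\mb a}$ be the law of the process with rates $N^2c_be^{A_b/N}$ and the same initial state as $\bb P^N$.

\begin{lemma}\label{l:tilt}
The laws of $Z^N$ under $\bb P^N_{\mb a}$ are tight. Let $z=(W,\rho)$ belong to the support of their limit along a subsequence. Then $z\in\mf A_\gamma$, $\varphi(\rho)\in L^2(0,T;H^1)$ and
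\begin{equation}\label{tilt}
\partial_tW_i=-\partial_i\varphi(\rho)+2\<\mb a,h^i_\rho\>_\rho .
\end{equation}
Along the same subsequence, for every $\delta>0$,
$$\varliminf_{N\to\infty}\frac1{N^d}\log\bb P^N[Z^N\in B_\delta(z)]\ge-\iint\|\mb a\|_\rho^2 .$$
\end{lemma}

\begin{proof}
We have
$$\log\frac{d\bb P^N_{\mb a}}{d\bb P^N}=M_T+\frac12\int_0^T\sum_bc_bA_b^2\,dt+O(N^{d-1}),$$
where $M$ is a $\bb P^N_{\mb a}$-martingale of variance $O(N^d)$. The relative entropy is thus $O(N^d)$, and tightness follows from Lemma~\ref{l:tight}.

Choose $\delta_N\to0$ so slowly that $\bb P^N_{\mb a}[Z^N\in B_{\delta_N}(z)]\ge1/\log N$, and let $\bb Q^N$ be $\bb P^N_{\mb a}$ conditioned on this event. Then $\bb Q^N[|M_T|]=o(N^d)$, so $\mc H(\bb Q^N|\bb P^N)=O(N^d)$. Moreover
$$-\log\bb P^N[Z^N\in B_{\delta_N}(z)]\le\mc H(\bb Q^N|\bb P^N).$$
By Lemma~\ref{l:tight}, $z\in\mf A_\gamma$, and $\bb Q^N$ concentrates on $z$. By Proposition~\ref{p:fick}(i), $N^{-d}\mc H(\bb Q^N|\bb P^N)\to\iint\|\mb a\|^2_\rho$. This proves the last assertion.

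Under $\bb P^N_{\mb a}$ the left side of \eqref{jumps} equals
$$\int_0^T\sum_b\big(N^{1-d}c_bA_b^F+N^{-d}c_bA_bA_b^F\big)dt+O(1/N)$$
plus a martingale of variance $O(N^{-d})$. Take the expectation under $\bb Q^N$, apply Proposition~\ref{p:fick}, and let $\epsilon\to0$. This gives \eqref{tilt} tested against $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ohm}]
The first part is Lemma~\ref{l:tilt} with $\mb a=\ell^E/2$, in view of \eqref{hh}. For the second, let $B(r)=\int_{1/2}^r\varphi$. This function is convex and nonnegative, and it vanishes exactly on $[\rho_-,\rho_+]$. Since $\varphi(\rho)\in L^2(0,T;H^1)$ and $\partial_t\rho\in L^2(0,T;H^{-1})$, the chain rule \cite[Lemme 3.3]{Br} gives
$$\int B(\rho_t)\,du=\int_0^t\!ds\int\nabla\varphi(\rho)\cdot\big(\sigma(\rho)E-\nabla\varphi(\rho)\big)\,du\le0 .$$
We used here that $E$ is constant and that $\sigma(\rho)\nabla\varphi(\rho)$ is a gradient. Thus $\rho_-\le\rho_t\le\rho_+$, and $\partial_tW=\sigma(\rho_-)E$.
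\end{proof}

\subsection{A controlled equation}
Call a pair $(\psi,G)$ \emph{regular} if $G\in L^2(0,T;L^\infty)$ is a vector field, and $\psi:[0,1]\to\bb R$ is a Lipschitz function of $\varphi$ which vanishes near $0$ and $1$ and satisfies $0\le\psi\le\sqrt\sigma$. We consider weakly continuous distributional solutions, with values in $[0,1]$, of
\begin{equation}\label{pde}
\partial_t\rho=\Delta\varphi(\rho)-\nabla\cdot(\psi(\rho)G).
\end{equation}

Suppose that $\rho^1,\rho^2$ have the same mass and solve \eqref{pde} with additional terms $\Delta s^k-\nabla\cdot r^k$, $k=1,2$, where $s^k,r^k\in L^2$. Then
\begin{equation}\label{stab}
\sup_t\|\rho^1_t-\rho^2_t\|_{-1}^2+\iint|\varphi(\rho^1)-\varphi(\rho^2)|^2\le C\Big(\|\rho^1_0-\rho^2_0\|^2_{-1}+\sum_k\iint\big(|r^k|^2+|s^k|\big)\Big),
\end{equation}
where $C=C(\psi,G)$ and $\|\cdot\|_{-1}$ is the $H^{-1}$ norm. Indeed, set $\zeta=\rho^1-\rho^2$ and $v=\varphi(\rho^1)-\varphi(\rho^2)$. Since $\varphi$ is monotone and Lipschitz, $\zeta v\ge v^2/C$. Hence
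$$\frac d{dt}\frac{\|\zeta\|_{-1}^2}2\le-\frac{\|v\|_2^2}C+\big(C\|G_t\|_\infty\|v\|_2+\|r^1-r^2\|_2\big)\|\zeta\|_{-1}+\|s^1-s^2\|_1,$$
and Gronwall's lemma applies.

\begin{lemma}\label{l:pde}
For a regular pair, \eqref{pde} has exactly one solution for each initial profile. Any two solutions satisfy $\|\rho^1_t-\rho^2_t\|_1\le\|\rho^1_0-\rho^2_0\|_1$.
\end{lemma}

\begin{proof}
Uniqueness follows from \eqref{stab}. Approximate $\varphi$ and $\psi$ uniformly by smooth functions with $\varphi_k'>0$ and $\psi_k(0)=\psi_k(1)=0$. Approximate $G$ in $L^2$ by smooth fields, and mollify the initial data. The resulting uniformly parabolic equations have classical solutions $\rho_k$ with values in $[0,1]$. They conserve mass and preserve order, and so they contract the $L^1$ distance.

By \eqref{stab}, $\rho_k$ converges in $C([0,T];H^{-1})$ to some $\rho$, and $\varphi(\rho_k)$ converges in $L^2$. By monotonicity its limit is $\varphi(\rho)$, so $\rho$ solves \eqref{pde}. The contraction passes to the limit by lower semicontinuity.
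\end{proof}

\begin{lemma}\label{l:lb}
Let $(\psi,G)$ be regular. Let $z=(W,\rho)\in\mf A_\gamma$ be the path such that $\partial_tW=-\nabla\varphi(\rho)+\psi(\rho)G$. Then, for every $\delta>0$,
$$\varliminf_{N\to\infty}\frac1{N^d}\log\bb P^N[Z^N\in B_\delta(z)]\ge-\frac14\iint|G|^2 .$$
\end{lemma}

\begin{proof}
Take $a^i$ from Lemma~\ref{l:corr} with $\vartheta=\psi/2\sigma$. Take a smooth field $\tilde G$ within $\epsilon$ of $G$ in $L^2$, and set $\mb a=\sum_i\tilde G_ia^i$. From a subsequence realizing the lower limit, extract one along which the laws of $Z^N$ under $\bb P^N_{\mb a}$ converge. Let $z'=(W',\rho')$ be in the support of the limit. By \eqref{tilt} and \eqref{hh},
$$\partial_tW'=-\nabla\varphi(\rho')+\psi(\rho')G+r,\qquad\iint|r|^2\le C\epsilon^2 .$$
By \eqref{stab}, $z'\in B_{\delta/2}(z)$ if $\epsilon$ is small. As $\psi\le\sqrt\sigma$, we have $\|\mb a\|_{\rho'}\le(\frac12+C\epsilon)|\tilde G|$. Apply the last part of Lemma~\ref{l:tilt} to $B_{\delta/2}(z')$, and let $\epsilon\to0$.
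\end{proof}

\subsection{The lower bound}
Fix $z=(W,\rho)$ with $I(z)<\infty$. Set $j=\partial_tW$, $v=\varphi(\rho)$ and $G=(j+\nabla v)/\sqrt{\sigma(\rho)}$, so that $I(z)=\frac14\iint|G|^2$.

Since $\rho$ itself need not belong to $H^1$, we contract it towards $1/2$ before mollifying. Let $k_\tau=\tau^{-d}k(\cdot/\tau)$ be a smooth probability kernel in the space variable, supported in the ball of radius $\tau$. Define
$$\rho^{\epsilon,\tau}=(1-\epsilon)\,k_\tau*\rho+\frac\epsilon2,\qquad
G^{\epsilon,\tau}=\frac{(1-\epsilon)\,k_\tau*j+\nabla\varphi(\rho^{\epsilon,\tau})}{\sqrt{\sigma(\rho^{\epsilon,\tau})}} .$$
Note that $G^{\epsilon,\tau}\in L^2(0,T;L^\infty)$.

\begin{lemma}\label{l:dense}
As $\tau\to0$ and then $\epsilon\to0$, $G^{\epsilon,\tau}\to G$ in $L^2$.
\end{lemma}

\begin{proof}
Fix $(t,u)$ and set $r=k_\tau*\rho_t(u)$. Denote by $\operatorname{Av}$ the average over the ball of center $u$ and radius $\tau$. We first show that almost everywhere
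\begin{equation}\label{max}
|\nabla\varphi(\rho^{\epsilon,\tau})|\le C_\epsilon\operatorname{Av}|\nabla v| .
\end{equation}
The left side vanishes if $\rho^{\epsilon,\tau}(t,u)\in(\rho_-,\rho_+)$. Otherwise, either $\rho_-=\rho_+$, or $r$ is at distance at least $\epsilon(1/2-\rho_-)>0$ from $[\rho_-,\rho_+]$. In both cases $\rho-r=q\,(v-\varphi(r))$ for a function $q$ with $C^{-1}\le q\le C_\epsilon$.

The mean of $\rho-r$ with weight $k_\tau(u-\cdot)$ is zero. Hence $\varphi(r)$ is the mean of $v$ with a weight proportional to $q\,k_\tau(u-\cdot)$, and $|\varphi(r)-\operatorname{Av}v|\le C_\epsilon\operatorname{Av}|v-\operatorname{Av}v|$. Therefore
$$|\nabla k_\tau*\rho_t(u)|\le\frac C\tau\operatorname{Av}|\rho-r|\le\frac{C_\epsilon}\tau\operatorname{Av}|v-\operatorname{Av}v|,$$
and \eqref{max} follows from the Poincar\'e inequality.

By \eqref{max}, $\nabla\varphi(\rho^{\epsilon,\tau})$ is dominated by a multiple of the maximal function of $|\nabla v|$, which belongs to $L^2$. As $\tau\to0$ it tends to zero almost everywhere on $\{\nabla v=0\}$.

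Let $\rho^\epsilon=(1-\epsilon)\rho+\epsilon/2$. At almost every point of $\{\nabla v\ne0\}$ we have $\rho\in(0,\rho_-)\cup(\rho_+,1)$ and $\rho^\epsilon\ne\rho_\pm$, and $v$ is differentiable in the $L^1$ sense. At such a point $|\rho-\rho(t,u)|$ is bounded by a multiple of $|v-v(t,u)|$. So $\rho$ is also differentiable in the $L^1$ sense, with gradient $\nabla v/\varphi'(\rho)$. By dominated convergence,
$$\lim_{\tau\to0}G^{\epsilon,\tau}=\frac{1-\epsilon}{\sqrt{\sigma(\rho^\epsilon)}}\Big(j+\frac{\varphi'(\rho^\epsilon)}{\varphi'(\rho)}\nabla v\Big)\quad\text{in }L^2,$$
where the last term is zero on $\{\nabla v=0\}$. The ratio of the derivatives is bounded and tends to one as $\epsilon\to0$, and $\sigma(\rho^\epsilon)\ge\sigma(\rho)/C$. We conclude by \eqref{energy} and dominated convergence.
\end{proof}

In general the paths $\rho^{\epsilon,\tau}$ have the wrong initial datum, and even the wrong mass. We correct this through the $L^1$ contraction, which does not depend on the size of the control. Its usefulness for lower bounds was shown, in another setting, by Fehrman and Gess \cite{FG}.

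Choose $\epsilon_n,\tau_n\to0$ such that $G^{\epsilon_n,\tau_n}\to G$ in $L^2$, and write $\tilde\rho_n=\rho^{\epsilon_n,\tau_n}$. By Proposition~\ref{p:sigma}, $\sigma$ is a continuous function of $\varphi$. We can thus choose $\psi_n$, as in the definition of a regular pair, with $\psi_n\ge(1-\epsilon_n)\sqrt\sigma$ on $[\epsilon_n/2,1-\epsilon_n/2]$. Set
$$G_n=G^{\epsilon_n,\tau_n}\sqrt{\sigma(\tilde\rho_n)}\big/\psi_n(\tilde\rho_n).$$
Then $(\psi_n,G_n)$ is regular, $\psi_n\to\sqrt\sigma$ uniformly, and $G_n\to G$ in $L^2$. By construction $\tilde\rho_n$ solves \eqref{pde} for this pair.

Let $z_n=(W_n,\rho_n)\in\mf A_\gamma$ be the path associated with $(\psi_n,G_n)$ in Lemma~\ref{l:lb}. By Lemma~\ref{l:pde},
$$\sup_t\|\rho_n(t)-\tilde\rho_n(t)\|_1\le\|\gamma-\tilde\rho_n(0)\|_1\to0 .$$
Therefore $\rho_n\to\rho$ and $\psi_n(\rho_n)G_n\to j+\nabla v$ in $L^1$, so that $z_n\to z$ in $\mc D$. Lemma~\ref{l:lb} now gives, for every $\delta>0$,
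\begin{equation}\label{lb}
\varliminf_{N\to\infty}\frac1{N^d}\log\bb P^N[Z^N\in B_\delta(z)]\ge-\lim_{n\to\infty}\frac14\iint|G_n|^2=-I(z).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:ldp}]
By \eqref{ub} and \eqref{lb}, the functional $I$ is lower semicontinuous and the weak large deviation principle holds \cite[Theorem 4.1.11]{DZ}. The exponential tightness of Lemma~\ref{l:tight} gives the full principle and the compactness of the level sets \cite[Lemma 1.2.18]{DZ}.
\end{proof}

\end{document}
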